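\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\tO}{\widetilde O}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sV}{\mathsf{V}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{Defi}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\title{The Overlap Gap Property and the Algorithmic Threshold\\ for Steiner Triple Systems in Random Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
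\maketitle

\begin{abstract}
We study the problem of finding a Steiner triple system in a random $3$-uniform hypergraph with $n$ vertices and density $p$. Such a system exists once $p$ is a large multiple of $(\log n)/n$, but Sah, Sawhney and Simkin observed an apparent barrier for constructive methods near $n^{-1/2}$. We prove that the barrier is real for stable algorithms, and that it is a sharp threshold located at
$p_*=(5/8)^{3/2}n^{-1/2}$.
For $p\le(1-\epsilon)p_*$ the model has a form of the Overlap Gap Property (OGP). This rules out stable algorithms, including polynomials of degree $o(p^{-2})$. For $p\ge(1+\epsilon)p_*$ we give a stable polynomial time algorithm which finds a Steiner triple system with high probability. The constant comes from Tutte's enumeration of two-coloured triangulations of the sphere.
\end{abstract}

\section{Introduction}

A \emph{Steiner triple system} (STS) on $[n]$ is a family of triples which contains every pair of points exactly once. One exists if and only if $n\equiv1,3\pmod 6$, and we assume this throughout. Let $H\sim\HH(n,p)$ contain each triple of $[n]$ independently with probability $p$. The threshold for $H$ to contain an STS with high probability (w.h.p.) was shown to be $n^{-1+o(1)}$ by Sah, Sawhney and Simkin~\cite{SSS}. After an improvement in~\cite{KKKMO}, its order $(\log n)/n$ was determined by Keevash~\cite{Kee} and by Jain and Pham~\cite{JP}.

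These proofs construct a spread distribution on systems and then apply a general theorem on thresholds. They give no efficient way of finding an STS in $H$. Sah, Sawhney and Simkin remark that there seems to be a barrier to finding absorbers algorithmically at density about $1/\sqrt n$, polynomially far above the existence threshold. This raises two questions. Is the barrier a feature of the search problem, or only of the absorption method? And at which density does the problem become tractable?

We answer both questions for stable algorithms, namely those whose output moves little when a few triples are resampled. Let
\begin{align}\label{eq:pstar}
\gamma\triangleq\frac{512}{125},\qquad p_*\triangleq\frac1{\sqrt{\gamma n}}=\frac{0.4941\ldots}{\sqrt n}.
\end{align}
Our main result, Theorem~\ref{thm:main}, shows that the sensitivity needed to find an STS jumps at $p_*$. If $p\ge(1+\epsilon)p_*$, a polynomial time algorithm of polylogarithmic sensitivity succeeds w.h.p. If $p\le(1-\epsilon)p_*$, every algorithm of sensitivity $o(p^{-2})$ fails w.h.p., whatever its running time. In particular, polynomials of degree $o(n)$ fail just below $p_*$, and polynomials of degree $o(n^2/\log^2n)$ fail at the existence threshold. The results are unconditional. The negative one concerns stable algorithms, and we do not claim it for all polynomial time algorithms.

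\subsubsection*{Outline of the proof}
The lower bound follows the scheme of Gamarnik and Jagannath~\cite{GJ}: interpolate the instance, and show that an output which moves continuously would have to cross a gap in the possible overlaps. In our setting the gap comes from topology. Given two systems $M$ and $M'$, glue the triples of $M\setminus M'$ to those of $M'\setminus M$ along common pairs. The result is a closed surface with black and white triangles. We show that such surfaces with $2m$ triangles and Euler genus $g$ number at most about $\gamma^m(Cg)^g$, uniformly in $g$ and including the non-orientable ones. Below $p_*$ it follows that at least half of all pairs lie on no surface in $H$ of size less than $cp^{-2}$. A very short stretch of the interpolation destroys the triple covering one of these pairs, and the output has to jump.

Above $p_*$ there are many spheres of logarithmic size. A sphere which lies in $H$ apart from one face can take the place of that face in a decomposition. We use such spheres to realize an explicit absorbing structure, and cover the remaining pairs by a nibble. Each choice is made by a local rule, which makes the algorithm stable.

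\subsubsection*{Prior results on OGP and on designs in random hypergraphs}
Gaps in overlaps were first used against algorithms by Gamarnik and Sudan~\cite{GS}. The continuity argument of~\cite{GJ} was extended to low degree polynomials in~\cite{GJW}. Our passage from the gap to a vanishing success probability uses positive correlation as in Huang and Sellke~\cite{HS}. It is closest to the argument of Mallarapu and Sellke~\cite{MS} for number partitioning; see also~\cite{GHLS} on isolated solutions. Li and Schramm~\cite{LS} showed that a problem with the OGP can be easy for unstable algorithms.

We know of no earlier computational lower bound for finding an STS in $\HH(n,p)$, and of no earlier polynomial time algorithm for $p=O(n^{-1/2})$. The closest precedent for the constant in~\eqref{eq:pstar} is the work of Luria and Peled~\cite{LP}. They used triangulated discs of logarithmic size, and another of Tutte's constants, to bound the threshold for simple connectivity of random complexes from above. The link between differences of designs and two-coloured surfaces is classical, see e.g.~\cite{CL}. Our count of orientable surfaces uses the mobiles of Bouttier, Di Francesco and Guitter~\cite{BDG}, which Chapuy~\cite{Cha} extended to higher genus. In the algorithm, replacing a triple by a sphere is an idea of Kwan, Sah, Sawhney and Simkin~\cite{KSSS}. Our template is a Lipschitz version of the refined absorbers of Delcourt and Postle~\cite{DP}. We also use R\"odl's nibble~\cite{Rod} and the fractional corrections of~\cite{BKLMO}.

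Section~\ref{sec:formalism} defines stability, and Section~\ref{sec:main} states the OGP and the main result. Section~\ref{sec:prelim} collects preliminary facts. Surfaces are counted in Section~\ref{sec:count}, and the lower bound is proved in Section~\ref{sec:lower}. Sections~\ref{sec:absorber} and~\ref{sec:upper} contain the algorithm. Section~\ref{sec:open} lists open questions.

\section{Stable algorithms formalism}\label{sec:formalism}

Constants $c,C>0$ may change from line to line. Once $\epsilon$ is fixed they may depend on it, and $\tO(\cdot)$ hides a factor $(\log n)^C$. We say that an event holds with \emph{very high probability} (w.v.h.p.) if it fails with probability $n^{-\omega(1)}$. We set $0^0=1$.

An \emph{algorithm} is a map $\cA(H,\xi)\in\mathbb R^{\binom{[n]}3}$, where the seed $\xi$ is independent of $H$ and is usually left out of the notation. A family of triples is identified with its indicator vector, so that $\|M-M'\|_2^2=|M\triangle M'|$. For $\tau\in[0,1]$, let $H_\tau$ be obtained from $H$ by resampling the status of each triple independently with probability $\tau$.

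\begin{Defi}
An algorithm is \emph{$D$-stable} if, with the same seed in both runs,
\[
\E\|\cA(H_\tau)-\cA(H)\|_2^2\le D\tau n^2\qquad\text{for all }\tau\in[0,1].
\]
\end{Defi}

The resampling deletes $O(\tau n^2)$ triples of a given STS on average. Thus $D$ plays the role of the number of repairs per deleted triple.

\begin{lemma}\label{lem:stable}
\textup{(a)} Suppose that for each seed the coordinates of $\cA$ are polynomials of degree at most $D$ in the indicators of the triples, and that $\E\|\cA(H)\|_2^2\le Cn^2$. Then $\cA$ is $2CD$-stable.

\textup{(b)} If $\sum_T\E\|\cA(H)-\cA(H\setminus\{T\})\|_2^2\le Dn^2$, the sum being over all triples, then $\cA$ is $2D$-stable.
\end{lemma}

\begin{proof}
Fix the seed and expand in the $p$-biased Fourier basis. Then
\[
\E\|\cA(H_\tau)-\cA(H)\|_2^2=2\sum_S\big(1-(1-\tau)^{|S|}\big)\|\hat\cA(S)\|_2^2\le2\tau\sum_S|S|\,\|\hat\cA(S)\|_2^2 .
\]
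In case (a) the last sum is at most $D\,\E\|\cA\|_2^2$. In general it equals $(1-p)\sum_T\E\|\cA(H)-\cA(H\setminus\{T\})\|_2^2$. Now average over the seed.
\end{proof}

\section{The OGP and the main result}\label{sec:main}

\begin{Defi}
A pair of points is \emph{$L$-frozen} in $H$ if any two Steiner triple systems $M,M'\subset H$ which cover it by different triples satisfy $|M\setminus M'|>L$.
\end{Defi}

So two solutions either agree on all frozen pairs, or have overlap more than $L$ below the maximum. This is the form of the OGP that we need.

\begin{theorem}\label{thm:ogp}
For every $\epsilon\in(0,1)$ there is $c>0$ such that, if $p\le(1-\epsilon)p_*$, then w.h.p.\ at least half of all pairs are $cp^{-2}$-frozen in $H\sim\HH(n,p)$.
\end{theorem}

\begin{theorem}[Main result]\label{thm:main}
For every $\epsilon\in(0,1)$ there are $c,C>0$ such that the following holds for $H\sim\HH(n,p)$.
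\begin{enumerate}
\item[\textup{(a)}] If $p\le(1-\epsilon)p_*$ and $\cA$ is $D$-stable with $D=o(p^{-2})$, then
\[
\pr\big(\|\cA(H)-M\|_2^2\le cp^{-2}\text{ for some STS }M\subset H\big)\to0 .
\]
\item[\textup{(b)}] If $p\ge(1+\epsilon)p_*$, there is a $(\log n)^C$-stable algorithm with running time $O(n^C)$ whose output is w.h.p.\ an STS contained in $H$.
\end{enumerate}
\end{theorem}

Part (a) allows any rounding or repair of the output within squared distance $cp^{-2}$. Lemma~\ref{lem:stable}(a) gives the following consequence.

\begin{coro}
If $p\le(1-\epsilon)p_*$, the conclusion of Theorem~\ref{thm:main}\textup{(a)} holds for all polynomials $\cA$ of degree $o(p^{-2})$ with $\E\|\cA(H)\|_2^2=O(n^2)$.
\end{coro}

\section{Preliminary technical results}\label{sec:prelim}

A \emph{gluing} is a connected surface obtained from black and white triangles by identifying some sides in pairs, always a black side with a white side. Its vertices are the resulting classes of corners. Unpaired sides are \emph{free}, and the gluing is \emph{closed} if there are none. It is \emph{simple} if its graph has no loops or parallel edges. A \emph{root} is a black triangle with an ordering of its corners. A closed gluing with $2m$ triangles and Euler genus $g$ has $3m$ edges and $m+2-g$ vertices. Let $a_{m,g}$ count the rooted ones up to isomorphism. Let $o_{m,g}$ and $s_{m,g}$ count those among them which are orientable and simple, respectively. By a \emph{sphere} we mean a simple closed gluing with $g=0$ and $m\ge2$.

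Let $a(x)=\sum_{m\ge1}a_{m,0}x^m$ and $s(z)=\sum_{m\ge1}s_{m,0}z^m=z+z^4+\cdots$. By duality these series count rooted bicubic planar maps and the $3$-connected ones. Tutte~\cite{Tut} proved that
\begin{align}\label{eq:tutte}
1+a(x)=\frac{(1-8x)^{3/2}-1+12x+8x^2}{32x^2},\qquad a(x)=s\big(x(1+a(x))^3\big).
\end{align}

\begin{lemma}\label{lem:gamma}
We have $s(1/\gamma)=1/4$ and $\limsup_m s_{m,0}^{1/m}=\gamma$.
\end{lemma}

\begin{proof}
At $x=1/8$ we have $a(x)=1/4$ and $x(1+a(x))^3=1/\gamma$, which gives the first claim. Suppose that $s$ has radius of convergence larger than $1/\gamma$. Differentiating~\eqref{eq:tutte} gives $a'\cdot(1-3x(1+a)^2s')=(1+a)^3s'>0$. Since $a'(1/8)$ is finite, the bracket on the left is nonzero at $x=1/8$. The implicit function theorem then makes $a$ analytic at $1/8$, which is false.
\end{proof}

The \emph{boundary} of a set of faces consists of the edges lying in exactly one of them. In a sphere, the boundary determines the set up to complementation.

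\begin{lemma}\label{lem:planar}
Let $J$ be a nonempty proper set of faces of a sphere, with $v$ vertices and $b$ boundary edges. Then $b\ge3$ and $v-|J|/2\ge2+b/6$. In particular $|J|\le2v-5$.
\end{lemma}

\begin{proof}
The boundary is a nonempty simple graph with even degrees, so $b\ge3$. The faces of $J$ span $(3|J|+b)/2$ edges, and by planarity this is at most $3v-6$.
\end{proof}

The next bound is standard.

\begin{lemma}\label{lem:crude}
The number of rooted maps with $E$ edges and Euler genus $g$, orientable or not, is at most $C^Eg^g$.
\end{lemma}

\begin{proof}
Choose a spanning tree, and then a spanning tree of the dual among the other edges. Exactly $g$ edges remain, and together with the first tree they form a map with one face. To rebuild the map, choose a plane tree with $2g$ half-edges attached ($C^E$ ways). Pair the half-edges, with or without twists (at most $(4g)^g$ ways). Finally draw non-crossing chords in the single face ($C^E$ ways).
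\end{proof}

We use three more known results. A graph is \emph{divisible} if its degrees are even and its number of edges is a multiple of $3$. It is \emph{decomposable} if its edges can be partitioned into triangles.

\begin{enumerate}
\item[(K1)] A graph with $N$ vertices and orientable genus $g$ can be made planar by deleting $O(\sqrt{gN})$ vertices~\cite{DV}. A planar graph with $N$ vertices can be split into components of order at most $B$ by deleting $O(N/\sqrt B)$ vertices~\cite{LT}.
\item[(K2)] For each divisible graph $Y$ there is a graph $A_Y$, containing $V(Y)$ as an independent set, such that $A_Y$ and $A_Y\cup Y$ are both decomposable~\cite{BKLO}.
\item[(K3)] Let $f$ be a function of independent Bernoulli variables whose means sum to at most $m$. If each variable affects $f$ by at most $d$, then $\pr(|f-\E f|\ge\lambda)\le2\exp(-\lambda^2/(2d^2m+d\lambda))$~\cite{McD}.
\end{enumerate}

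\section{Counting two-coloured surfaces}\label{sec:count}

This section proves the following bound.

\begin{theorem}\label{thm:count}
For each $0<z<1/\gamma$ there is $C$ such that $s_{m,g}\le Cz^{-m}(Cg)^g$ for all $m$ and $g$.
\end{theorem}

We treat orientable gluings first, then all gluings, and then simple ones.

\begin{lemma}\label{lem:orientable}
If $0<\eta\le1$ and $x=(1-\eta)/8$, then $\sum_mo_{m,g}x^m\le10\,(2048\,g\,\eta^{-4})^g$.
\end{lemma}

\begin{proof}
Direct the sides of the root cyclically, following the order of its corners. By orientability this extends to all edges so that every triangle is a directed cycle. Let the height $h(v)$ be the directed distance to $v$ from the first corner $v_0$ of the root. The \emph{slack} of an edge $u\to v$ is $h(u)+1-h(v)\ge0$. The slacks around a triangle sum to $3$. Call an edge \emph{tight} if its slack is $0$. The heads of tight edges are exactly the vertices other than $v_0$.

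Let $e$ be tight with head $v$. Start in the white triangle of $e$ and turn around $v$, away from $e$, until the next tight edge $e^+$ with head $v$ is reached. Edges around $v$ point in and out alternately, so $e^+$ is reached from its black triangle. Every edge crossed during this turn is either not tight, or tight with its head higher than $v$.

The \emph{mobile} has as nodes the triangles and the vertices other than $v_0$. An edge which is not tight gives an arc between its two triangles. A tight edge gives an arc between its white triangle and its head. At a triangle we record its colour and its three sides in cyclic order, with their slacks and arcs. At a vertex we record the cyclic order $e\mapsto e^+$. We also record the root.

The mobile determines the gluing. Indeed, suppose that two gluings have the same mobile, and use downward induction on height in the first. The turn starting at $e$ crosses only identifications already known to agree. So in both gluings it ends at the same black side, and that side is glued to the white side of $e^+$.

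The same induction shows that all triangles at $v\ne v_0$ lie in the component of the node $v$. Hence triangles sharing any edge lie in the same component, and the mobile is connected. It has $3m+1-g$ nodes and $3m$ arcs. Cutting $g$ suitable arcs leaves a tree with $2g$ stubs, and these can be paired again in at most $(2g)^g$ ways.

Give weight $x$ to each white triangle and $\zeta=\eta^2/32$ to each stub. Consider what may hang from an arc leading away from the root: a stub or a subtree. Let its total weight be $\sV$ if the arc leads to a vertex, and $\sB_d$ or $\sW_d$ if it leads to a black or white side of slack $d$. These weights are the least nonnegative solution of
\begin{align*}
\sB_3&=\zeta+1,& \sW_3&=\zeta+x\sV^2,\\
\sB_2&=\zeta+2\sW_1,& \sW_2&=\zeta+2x\sV\sB_1,\\
\sB_1&=\zeta+2\sW_2+\sW_1^2,& \sW_1&=\zeta+x(2\sV\sB_2+\sB_1^2),\\
\sV&=\zeta+\textstyle\sum_{j\ge0}\sW_0^j,& \sW_0&=\zeta+2x(\sV\sB_3+\sB_1\sB_2).
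\end{align*}
Each right side is at most the corresponding left side at
\[
\sV=2,\quad \sB_3=1+\zeta,\quad \sB_1=\sB_2=\tfrac\eta4,\quad \sW_3=1,\quad \sW_0=\tfrac12-\tfrac\eta8,\quad \sW_1=\sW_2=\tfrac\eta4\sW_0 .
\]
So these values bound the least solution. The root has ten patterns of slacks, each of total weight at most $1$. Therefore $\sum_mo_{m,g}x^m\le10\,\zeta^{-2g}(2g)^g$.
\end{proof}

\begin{lemma}\label{lem:all}
For each $0<x<1/8$ there is $C$ such that $\sum_ma_{m,g}x^m\le C(Cg)^g$ for all $g$.
\end{lemma}

\begin{proof}
We will choose a large $B$ and then a small $\delta$. By Lemma~\ref{lem:crude}, the terms with $m\le B+g/\delta$ contribute at most $C(Cg)^g$. So assume $m>B$ and $g<\delta m$. From here until the choice of $B$, all constants are absolute.

Apply (K1) to the cubic dual graph. If the surface is not orientable, apply it in the orientable double cover and project the deleted edges. This cuts the gluing along $O(m/\sqrt B+\sqrt{gm})$ edges into pieces with at most $B$ triangles. The Euler genera of the pieces sum to at most $g$. Cut each piece of positive Euler genus into single triangles. In total we have cut
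\[
b\le b_0\triangleq Cm\big(B^{-1/2}+\delta^{1/2}+B\delta\big)
\]
edges. Every piece now has genus $0$ and at least one free side.

Consider a piece with $t$ triangles and $d$ free sides, so that $1\le d\le3B$. Add at most $d/3$ triangles to balance the colours, and pair all free sides orientably. This takes at most $d$ identifications. The result is a closed orientable gluing of Euler genus at most $2d$, with at most $\min(B,t/2+d/6)$ white triangles. The piece, with its free sides numbered and directed, is recovered by listing these sides in the closed gluing. Lemma~\ref{lem:orientable} with $\eta=1/(2B)$ shows that there are at most $8^{t/2}B^{Cd}$ such pieces.

Contract each piece to a point in the dual graph. This gives a connected multigraph with $b$ edges and Euler genus at most $g$. By Lemma~\ref{lem:crude} there are at most $(g+1)C^bg^g$ of these. The gluing is determined by this multigraph, a numbered piece for each of its vertices, and the root. The values of $t$ sum to $2m$ and those of $d$ sum to $2b$. Hence
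\[
a_{m,g}\le6m(g+1)\,b_0\,B^{Cb_0}\,8^mg^g .
\]
Fix $x<x_1<1/8$. For $B$ large and then $\delta$ small, the right side is $O(x_1^{-m}g^g)$. Summing over $m$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We use the substitution behind~\eqref{eq:tutte} on an arbitrary surface. Choose $x<1/8$ with $z=x(1+a(x))^3$. Take a rooted simple closed gluing and fix a direction on each edge. At each edge, either do nothing, or slit it and insert a rooted closed gluing of genus $0$, slit along the first side of its root. Black sides are joined to white sides. The inserted gluing is $3$-colourable, so it has no loops, and it becomes a disc bounded by two parallel edges. Thus the surface is unchanged.

The operation is injective. Suppose that we have recognized an original triangle, as we can for the root, and let $uv$ be one of its sides. By simplicity, all edges joining $u$ to $v$ in the new gluing come from the insertion at this side. Turn once around $u$, starting across this side. The triangle entered after the last edge to $v$ is the original neighbour. In this way we recover the original gluing, and then the insertions.

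Each of the $3m$ edges contributes a factor $1+a(x)$. Therefore $s_{m,g}z^m\le\sum_{m'}a_{m',g}x^{m'}$, and Lemma~\ref{lem:all} applies.
\end{proof}

\section{OGP is an obstruction to stability. Proof of the lower bound}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:ogp}]
Let $L=cp^{-2}$. Suppose that a pair $uv$ is not $L$-frozen, as witnessed by $M$ and $M'$. The families $M\setminus M'$ and $M'\setminus M$ cover the same pairs, each once. Colour them black and white, glue along common pairs, and keep the component containing $uv$. Distinct edges of this closed gluing carry distinct pairs, so it is simple. It has $2m$ triangles with $2\le m\le L$. Root it so that the first two corners have labels $u$ and $v$. Its other $m-g\ge1$ vertices have labels in $[n]$, possibly repeated, and its triangles are distinct triples of $H$. Call such a labelled gluing a \emph{witness} for $uv$.

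Apply Theorem~\ref{thm:count} with $z=(1-\epsilon)/\gamma$, and put $\beta=np^2/z\le1-\epsilon$. The expected number of witnesses for $uv$ with given $m$ and $g$ is at most
\[
s_{m,g}\,n^{m-g}p^{2m}\le C\beta^m(Cg/n)^g .
\]
The terms with $1\le g\le n/(2C)$ sum to $O(1/n)$. If $g>n/(2C)$, then also $m>n/(2C)$, and the term is at most $C(2C\beta m/n)^m=C(2Cp^2m/z)^m$. For $c\le z/(4C)$ this is at most $C2^{-m}$, so these terms sum to $o(1)$. Now fix $m_0$. The terms with $g=0$ and $m>m_0$ sum to $O((1-\epsilon)^{m_0})$. Witnesses with $g=0$, $m\le m_0$ and a repeated label contribute $O(1/n)$. By Markov's inequality, with probability $1-O((1-\epsilon)^{m_0})-o(1)$, at most $\frac16\binom n2$ pairs have a witness of any of these kinds.

Let $X$ count the remaining witnesses, over all pairs. These are spheres of bounded size with distinct labels. Lemma~\ref{lem:gamma} gives $\E X\le s(np^2)\binom n2\le\frac14\binom n2$. If two of them share $f\ge1$ triples and $v$ vertices, then $f\le2v-4$. Since $p=O(n^{-1/2})$, such pairs contribute $O(n^{4-v+f/2})=O(n^2)$ to the variance. So w.h.p.\ $X\le\frac13\binom n2$. As $m_0$ was arbitrary, the theorem follows.
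\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(a)}]
Fix $K>0$ and let $\tau=K/n^2$. The union $H^+=H\cup H_\tau$ is a binomial hypergraph of density $(1+o(1))p$. By Theorem~\ref{thm:ogp}, w.h.p.\ at least half of all pairs are $L$-frozen in $H^+$, where $L=c_1p^{-2}$ and $c_1$ depends only on $\epsilon$. Take $c=c_1/8$, and call the event in the theorem \emph{success}. Upon success on $H$, let $M$ be the first STS witnessing it. Define $M'$ in the same way for $H_\tau$.

Condition on the seed, $H$ and $H^+$, and suppose that $\cA$ succeeds on $H$ and half of the pairs are frozen. Then at least $\frac16\binom n2$ triples of $M$ contain a frozen pair. They are missing from $H_\tau$ independently, each with probability $\tau(1-p)\ge\tau/2$. So one of them is missing, except with probability at most $e^{-K/30}$. If this happens and $\cA$ also succeeds on $H_\tau$, then $\|M-M'\|_2^2>2L$, and hence
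\[
\|\cA(H)-\cA(H_\tau)\|_2>\sqrt{2L}-2\sqrt{L/8}=\sqrt{L/2}.
\]
By stability, the last inequality has probability at most $2DK/L=o(1)$.

Given the seed, the set of resampled triples and the status of all other triples, $H$ and $H_\tau$ are independent and identically distributed. Jensen's inequality therefore gives
\[
\pr(\text{success})^2\le\pr(\text{success on both})\le e^{-K/30}+o(1).
\]
Since $K$ is arbitrary, the proof is complete.
\end{proof}

The same lower bound holds for Latin squares in the random tripartite hypergraph with three parts of size $n$. There the part of each vertex of a witness is determined by the root, so each vertex again has at most $n$ possible labels.

\section{Construction of the absorber}\label{sec:absorber}

From now on $p\ge(1+\epsilon)p_*$. If $\sum_ip_i\le p$, the seed can extract from $H$ independent \emph{layers} $H^i\sim\HH(n,p_i)$, all contained in $H$. To do so, keep each triple of $H$ with probability $(1-\prod_i(1-p_i))/p$, and assign it a set of layers drawn from the product law conditioned to be nonempty. We use:
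\begin{itemize}
\item one layer $H^0$ of density $p_0=(1+\epsilon/2)p_*$;
\item $r=\tO(1)$ layers $H^{1,j}$ of density $p_1=\epsilon p_*/(4r)$;
\item $O(\log\log n)$ layers $H^{2,j}$ and one layer $H^3$, of densities $p_2,p_3=\tO(1/n)$.
\end{itemize}

\subsection{A deterministic template}

We first ignore $H$ and allow all triples.

\begin{lemma}\label{lem:template}
Let $\log^6n\le q=\tO(1)$, and let $Z$ be a graph on $[n]$ of maximum degree at most $3n/q$. In polynomial time one can construct a graph $F\supset Z$, a family $\cR$ of triangles of $F$, and a polynomial time map $Z'\mapsto\cD(Z')\subset\cR$ on subgraphs of $Z$, such that:
\begin{enumerate}
\item[\textup{(i)}] $F$ has maximum degree at most $\Delta\triangleq Cnq^{-1/2}\log^2n$, and every pair lies in $O(1)$ members of $\cR$;
\item[\textup{(ii)}] if $Z'$ is divisible, then $\cD(Z')$ is a triangle decomposition of $Z'\cup(F\setminus Z)$;
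\item[\textup{(iii)}] $|\cD(Z')\triangle\cD(Z'')|\le C\log^2n\cdot|Z'\triangle Z''|$ for all $Z',Z''\subset Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Number the points $0,\dots,n-1$. Consider the dyadic intervals of length $2^j$, for levels $0\le j\le\lceil\log_2n\rceil$, and write $I^+$ for the parent of $I$. Say that $I$ and $K$ are \emph{joined} if some edge of $Z$ has one end in $I$ and the other in $K$. Define an auxiliary multigraph with two kinds of \emph{links}.
\begin{itemize}
\item For each unordered pair of distinct joined intervals $I,K$ of the same level, there is a link $e(I,K)$ from $\min I$ to $\min K$. Its successors are $e(I^+,K^+)$, $d(I,K)$ and $d(K,I)$.
\item For joined $I,K$, with $I$ below the top level and $K$ of level at least that of $I$, there is a link $d(I,K)$ from $\min I$ to $\min I^+$. If $K$ is the top interval, the link is \emph{terminal}. Otherwise its successor is $d(I,K^+)$.
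\end{itemize}
Omit all loops, also from the lists of successors. A non-terminal link and its successors form a multigraph with even degrees. The terminal links form a forest, since each point has at most one of them leading to a smaller point. Each link has at most four predecessors and $O(\log^2n)$ descendants. An interval of level $j$ is joined to at most $\min(3n2^j/q,\,n/2^j+1)=O(nq^{-1/2})$ intervals of any given level $j'\ge j$. So each point meets $O(nq^{-1/2}\log^2n)$ links. The links $e(I,K)$ of level $0$ correspond to the edges of $Z$.

Give each link four paths of length $3$ between its ends, and reserve a different one for each predecessor. Also arrange the edges of $Z$ as the nodes of a balanced binary tree, and give each node other than the root three $4$-cycles. We embed all these graphs edge-disjointly, avoiding $Z$, as explained below.

Given $Z'$, we partition $Z'$, the paths and the cycles into \emph{blocks}, one for each link. Process the links with predecessors first. The \emph{strands} of a link are its paths not yet taken, and its edge of $Z$ if it has one and this lies in $Z'$. Put the strands in the block. If their number is odd and the link is not terminal, add the reserved path of each successor. All non-terminal blocks then have even degrees. If $Z'$ has even degrees, the terminal links with an odd number of strands form a subgraph of a forest with even degrees. So there are none, and all blocks have even degrees.

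Only blocks containing an edge of $Z'$ have a size not divisible by $3$. Process the binary tree upwards. The block of a node receives the $4$-cycles passed on by its children. Unless the node is the root, it then takes $0$, $1$ or $2$ of its own cycles to make its size divisible by $3$, and passes the rest to its parent. If $Z'$ is divisible, all blocks are now divisible, including that of the root.

Each link has $O(1)$ possible blocks, all of bounded size. For each link and each possible divisible block $Y$, embed a separate copy of the graph $A_Y$ from (K2). Let $F$ be the union of $Z$ and everything embedded. Let $\cD(Z')$ use the decomposition of $A_Y\cup Y$ for each divisible block $Y$ that occurs, and that of $A_Y$ for all other copies. Let $\cR$ consist of the triangles of all these decompositions. This gives (ii), and every pair lies in $O(1)$ members of $\cR$. Changing one edge of $Z'$ affects only its link, the descendants of that link, and its ancestors in the binary tree. This gives (iii).

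It remains to describe the two embeddings. In each we have $O(nd)$ graphs of bounded size, where $d=nq^{-1/2}\log^2n=o(n)$. Each has an independent set of prescribed vertices, and each point is prescribed $O(d)$ times. Place the other vertices one at a time. Avoid the points already chosen $C'd$ times, of which there are at most $n/2$ if $C'$ is large. Also avoid the $O(d)$ points which would repeat an edge, or a vertex of the current graph. A choice always remains, and each point ends up in $O(d)$ graphs. This proves (i).
\end{proof}

\subsection{Chains of spheres}

Fix a set $W$ of $\lfloor\epsilon n/4\rfloor$ points. Let $U=[n]\setminus W$ and $u=|U|$, so that $\gamma up_0^2\ge1+\epsilon/2$.

Let $\cU$ be the set of rooted spheres with $2k$ faces which have a white face vertex-disjoint from the root. We call them \emph{units}. The root is the \emph{entry}. In each unit fix one such white face, with an ordering, as the \emph{exit}. The other $2k-2$ faces are \emph{inner}. Attaching an octahedron at a white face of a sphere with $2(k-3)$ faces gives a unit, so $|\cU|\ge s_{k-3,0}/k$. By Lemma~\ref{lem:gamma} we can fix $k=k(\epsilon)$ with
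\begin{align}\label{eq:mu}
\mu\triangleq|\cU|\,(up_0^2)^{k-1}\ge20(k+2)^6 .
\end{align}
This is the only place where the algorithm needs the value of $\gamma$.

Let $\ell=\lceil\log_2n\rceil$. A \emph{chain on} a triple $T\subset U$ is a sequence of $\ell$ units, with the exit of each identified with the entry of the next. Its vertices are labelled by distinct points of $U$, and the first entry is $T$ in increasing order. The \emph{triples} of the chain are the inner faces and the last exit. Together with $T$ they form a sphere in which $T$ is black. The \emph{edges} of the chain are all edges of this sphere.

By~\eqref{eq:mu}, the expected number of chains on $T$ with all triples in $H^0$ is at least $2^\ell p_0\ge1$. Use the seed to mark chains independently, with probability equal to the reciprocal of this expectation. A chain is \emph{alive} if it is marked and its triples lie in $H^0$. Let $S(T)$ be the first alive chain on $T$ in a fixed order, if there is one.

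\begin{lemma}\label{lem:overlap}
Fix a chain $\Sigma$ on $T$. Let $\Sigma'$ be a uniformly random chain on $T'$, let $N$ be the number of their common triples, and let $i_0=|T'\cap V(\Sigma)|$. Then:
\begin{enumerate}
\item[\textup{(i)}] $\E p_0^{-N}\le2/p_0$;
\item[\textup{(ii)}] if $T'=T$, then $\E p_0^{-N}=\tO(1)$;
\item[\textup{(iii)}] if $i_0\le1$, then $\E\big[p_0^{-N};\ \Sigma\text{ and }\Sigma'\text{ share an edge}\big]=\tO(n^{i_0-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reveal $\Sigma'$ one unit at a time. For a given unit, let $i$, $a$ and $i'$ count its entry vertices, its non-entry vertices and its exit vertices that lie in $V(\Sigma)$. Thus $i'\le a$. Let $f$ count its inner faces which are triples of $\Sigma$. Writing $[\cdot]$ for an indicator, give the step the weight
\[
\omega=p_0^{-f-[i'=3]+[i=3]} .
\]
The indicators telescope, and the last exit can be a common triple only if its vertices lie in $V(\Sigma)$. Hence $p_0^{-N}\le p_0^{-[i_0=3]}\prod\omega$. We bound the conditional expectation of $\omega$ over three kinds of steps.

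\emph{Idle steps} have $i\le2$ and $a=0$. They have $\omega=1$.

\emph{Full steps} have $f=2k-2$, and so $i=i'=3$. The inner faces then form a set of $2k-2$ faces of the sphere of $\Sigma$, bounded by the entry and the exit. So, given the ordered entry, the exit triple determines the labelled unit. Its vertices are within distance $k+1$ of a fixed entry vertex in $\Sigma$. Each vertex of $\Sigma$ lies in at most two consecutive units, so there are at most $2(k+2)^2$ such vertices. Each labelled unit has probability $(1+o(1))/(|\cU|u^{k-1})$. By~\eqref{eq:mu}, full steps contribute at most $(8+o(1))(k+2)^6/\mu\le1/2$.

\emph{Other steps} with given $a,f,i'$ have probability $\tO(n^{-a})$. They contribute $\tO(n^{-\kappa})$, where $\kappa=a-(f+[i'=3]-[i=3])/2$. If $i+a\le2$, then $\kappa=a\ge1$. If $i+a\ge3$, Lemma~\ref{lem:planar} gives $f+[i=3]+[i'=3]\le2(i+a)-5$, and so
\[
\kappa\ge\tfrac52-i+[i=3]\ge\tfrac12 .
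\]

Idle and full steps require different values of $i$. So each step has conditional expected weight at most $1+\tO(n^{-1/2})$, which proves (i). In (ii), either all steps are full, which contributes at most $2^{-\ell}\le1/n$ to $\E\prod\omega$, or the first step that is not full has $i=3$ and contributes $\tO(n^{-1/2})$. Multiplying by $1/p_0$ gives (ii).

In (iii), consider the first unit with $i+a\ge2$. It has $i\le1$ and $\kappa\ge2-i$. If it is the first unit of the chain, then $i=i_0$. If it is a later unit and $i=1$, then the preceding step has $a=\kappa=1$. In all cases we gain a factor $\tO(n^{i_0-2})$. Summing over the position of this unit proves (iii).
\end{proof}

\begin{prop}\label{prop:chains}
There are $\theta=(\log n)^{-C}$ and $\Lambda=(\log n)^{C'}$ with the following property. Call a pair \emph{light} if it is an edge of $S(T)$ for at most $\Lambda n$ triples $T$. Call $T$ \emph{good} if $S(T)$ exists and all its edges are light. Then w.h.p.\ at least $\theta\binom u3$ triples are good.
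\end{prop}

\begin{proof}
Let $X_T$ count the alive chains on $T$, so that $\E X_T=1$. Given that $\Sigma$ is alive, the expectations in Lemma~\ref{lem:overlap} bound the expected number of other alive chains on $T'$ of the corresponding kind. Part (ii) gives $\E X_T^2=\tO(1)$. Hence $\pr(X_T>0)\ge3\theta$ for a suitable $\theta$.

Let $T$ and $T'$ be disjoint. A fraction $\tO(1/n)$ of the chains on $T$ meet $T'$. Using (i) for these and (iii) for the others gives $\mathrm{Cov}(X_T,X_{T'})=\tO(n^{-1/2})$. Both $[X_T>0]$ and $X_T-[X_T>0]$ are increasing functions of $H^0$ and the marks. By Harris's inequality, the same bound therefore holds for the covariance of the indicators. Only a fraction $O(1/n)$ of the pairs $T,T'$ intersect. By Chebyshev's inequality, w.h.p.\ $S(T)$ exists for at least $2\theta\binom u3$ triples.

Given that $\Sigma$ is alive, the expected number of $T'$ for which $S(T')$ shares an edge with $\Sigma$ is $\tO(n)$. This follows from (iii) for $i_0\le1$, and only $\tO(n)$ triples have $i_0\ge2$. So the expected number of pairs $(T,T')$ whose chains share an edge is $\tO(n^4)$. A triple whose chain has an edge that is not light accounts for more than $\Lambda n$ such pairs. If $C'$ is large, the expected number of these triples is $o(\theta n^3)$.
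\end{proof}

\subsection{Simulating every triangle of the template}

Chains stand in for a positive proportion $\theta$ of all triples, whereas we need every member of $\cR$. We therefore reduce a prescribed triple to two random ones. Fix a sphere $Q$, the \emph{collar}, in which every $3$-cycle is a face and which has three vertex-disjoint faces with no edges between them. A fine triangular subdivision of the octahedron will do. One of the three faces is the root, and we take it to be black. The other two are the \emph{holes}.

Set $\eta=\theta^2/(\Lambda\log n)$ and $r=\lceil\theta^{-2}\log^2n\rceil$. Choose an integer $q=\tO(1)$ so large that the quantity $\Delta$ in Lemma~\ref{lem:template} satisfies
\begin{align}\label{eq:Delta}
r\Delta\log^3n\le\eta n .
\end{align}
Distribute $[n]$ evenly over the cells of a $q\times q$ array, and let $Z$ join two points if they share a row or a column. Its degrees are at most $3n/q$, and any two points have at least $n/(2q^2)$ common neighbours. Take $F$, $\cR$ and $\cD$ from Lemma~\ref{lem:template}. Each point lies in $O(\Delta)$ members of $\cR$.

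A \emph{placement} for $R\in\cR$ is an injective labelling of $Q$ which sends the root to $R$ in increasing order, the vertices of the holes into $U$, and all other vertices into $W$. Its \emph{triples} are the $2|V(Q)|-7$ faces other than the root and the holes. The expected number of placements for $R$ with all triples in $H^{1,j}$ is $n^{1/2-o(1)}$. In round $j\le r$, mark placements independently so that the expected number of marked ones among these is $1/2$. Call these placements \emph{alive}.

A placement with holes $T_1,T_2$ is \emph{complete} if $S(T_1)$ and $S(T_2)$ exist and are edge-disjoint. Its \emph{gadget} $\Gamma$ consists of the edges of these two chains and the edges of the collar outside the root and the holes. The former lie in $U$, and the latter meet $W$.

Suppose that $\Gamma$ contains no edge of $R$. Then $\Gamma$ and $\Gamma\cup R$ both decompose into triples of $H$. For $\Gamma\cup R$, start from the white faces of the collar. For $\Gamma$, start from its black faces other than $R$. If a hole $T$ is among the chosen faces, replace it by the white faces of $S(T)$. Otherwise add the black faces of $S(T)$ other than $T$.

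Let $\cI_j$ consist of the complete alive placements of round $j$ whose gadget is edge-disjoint from those of all other complete alive placements of that round. Let $F_j$ be the union of $F$ and the gadgets of $\cI_1,\dots,\cI_{j-1}$. A member of $\cI_j$ is \emph{accepted} if its gadget has no edge in $F_j$. Each $R$ selects its first accepted placement, if any, and we denote the gadget by $\Gamma_R$. The selected gadgets are edge-disjoint from each other and from $F$.

\begin{prop}\label{prop:gadgets}
W.v.h.p.\ $F_{r+1}$ has maximum degree at most $\eta n$. W.h.p.\ every $R\in\cR$ selects a gadget.
\end{prop}

\begin{proof}
Fix a point $v$ and a round. Consider configurations consisting of a placement and edge-disjoint chains on its two holes. The expected number of configurations which contain $v$ and have all three parts alive is $O(\Delta+|\cR|\log n/n)=O(\Delta\log n)$. Each triple of a configuration has at least two edges in its gadget. So configurations with edge-disjoint gadgets share no triples or marks, and are alive independently. The probability that $t$ such configurations are alive is at most $(C\Delta\log n)^t/t!$. Take $t=\lceil\Delta\log^2n\rceil$. Gadgets have bounded degrees, so~\eqref{eq:Delta} gives the first claim.

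For the second, condition on $S(\cdot)$ and on the rounds before $j$. Assume the conclusion of Proposition~\ref{prop:chains}, and that $F_j$ has maximum degree at most $\eta n$. Call a placement for $R$ \emph{suitable} if it is complete, has good holes, and has a gadget avoiding $F_j$. At most $\eta n^2\cdot\Lambda n=o(\theta n^3)$ good triples have a chain with an edge in $F_j$. In a uniformly random placement, the holes are within total variation distance $O(1/n)$ of independent uniform triples. They are good with chains sharing an edge with probability $\tO(n^{-2})$. The remaining edges of the gadget hit $F_j$ with probability $O(\eta)$. So at least a fraction $\theta^2/2$ of the placements are suitable.

Condition further on a suitable placement $\varphi$ being alive. A \emph{rival} is another alive placement of this round which belongs to $R$, or is complete with a gadget sharing an edge with that of $\varphi$. We claim that the expected number of rivals is at most $1/2+o(1)$.

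Placements sharing no triple with $\varphi$ are unaffected by the conditioning. Those for $R$ contribute at most $1/2$. An edge meeting $W$ lies in $O(\Delta/n+|\cR|/n^2)$ of their gadgets in expectation. A light edge inside $U$ lies in $O(|\cR|\Lambda/n^2)$ of them. Summing over the gadget of $\varphi$ gives $O(\Lambda\Delta\log n/n)=o(1)$.

Now consider placements for $R'\in\cR$ in which a given nonempty set $J$ of faces of $Q$ is the set of triples shared with $\varphi$. Let $J$ have $a$ vertices outside the root, and let $R'$ have $i$ points in the collar of $\varphi$. The contribution is $O(n^{-a}p_1^{-|J|})=\tO(n^{-(a-|J|/2)})$. Lemma~\ref{lem:planar} gives $a-|J|/2\ge5/2-i$. For $i\le2$ there are $O(n^{2-i})$ choices of $R'$, so the total is $\tO(n^{-1/2})$. For $i=3$ there are $O(1)$ choices, and we apply the lemma to $J$ together with the root. This set and its complement both have at least two faces. Its boundary is therefore not a $3$-cycle, and has $b\ge4$ edges. So $a-|J|/2\ge(b-3)/6\ge1/6$, and the claim follows.

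A suitable alive placement without rivals is accepted, and $R$ has at most one such placement. So $R$ obtains an accepted placement in round $j$ with conditional probability at least $\frac{\theta^2}2\cdot\frac12\cdot\frac13$. The probability that the degree bound persists and $R$ fails in all rounds is at most $e^{-r\theta^2/12}=n^{-\omega(1)}$. A union bound over $\cR$ completes the proof.
\end{proof}

\section{Continuous dependence. Proof of the upper bound}\label{sec:upper}

It remains to cover the pairs outside the absorber in a stable way. Let $p_3=q^2\log^2n/n$ and $\rho_j=(1-e^{-3})^j$. Let $j_*=O(\log\log n)$ be the least integer with $\rho_{j_*}\le1/(8np_3)$, and put $p_2=2/(n\rho_{j_*}^2)$. Call a graph on $[n]$ \emph{admissible} if its complement has maximum degree at most $\eta n$.

\begin{lemma}\label{lem:nibble}
There is a polynomial time procedure which, for admissible $G$, returns a family $\mathcal N(G)$ of edge-disjoint triangles of $G$ from the layers $H^{2,j}$, $0\le j<j_*$, such that:
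\begin{enumerate}
\item[\textup{(i)}] w.v.h.p.\ the uncovered part of $G$ has maximum degree at most $1/(4p_3)$;
\item[\textup{(ii)}] $\E|\mathcal N(G)\triangle\mathcal N(G')|=\tO(|G\triangle G'|)$ for admissible $G$ and $G'$;
\item[\textup{(iii)}] deleting a fixed triple from a fixed layer changes $\mathcal N(G)$ by $\tO(1/n)$ triples in expectation.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Weights.} Suppose that the edge $e$ lies in $t_e$ triangles and $k_e=\Theta(n^3)$ copies of $K_5$ in $G$. For such a copy $K$ and a triangle $T\subset K$, let $\psi_{e,K}(T)$ be $-1/6$ if $|T\cap e|=1$ and $1/3$ otherwise. Let it vanish for $T\not\subset K$. Its sum over the triangles containing a given edge is $1$ for $e$, and $0$ for any other edge. For triangles $T$ of $G$ put
\[
w(T)=\frac1n+\sum_{e\in G}\frac{1-t_e/n}{k_e}\sum_{K\supset e}\psi_{e,K}(T),
\]
and put $w(T)=0$ for other triples. The weights at each edge of $G$ sum to $1$, and each triangle has weight $(1+O(\eta))/n$.

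Adding one edge $f$ to $G$ changes $w$ by $O(1)$ in $\ell_1$. Indeed, the new triangles and the $O(n^3)$ new copies of $K_5$ contribute $O(1)$. For the $O(n)$ edges $e$ meeting $f$, both $t_e/n$ and $\log k_e$ change by $O(1/n)$. For the other edges, $t_e$ is unchanged and $\log k_e$ changes by $O(n^{-2})$. Passing through $G\cup G'$, we get $\|w-w'\|_1=O(|G\triangle G'|)$.

\emph{Rounds.} Let $G_0=G$. In round $j$, \emph{propose} each triangle $T$ of $G_j$ which lies in $H^{2,j}$ and for which a fresh uniform variable from the seed is below $w(T)/(p_2\rho_j^2)$. This has probability $w(T)/\rho_j^2=\tO(1/n)$. Keep the proposals sharing no edge with another proposal, and remove their edges to form $G_{j+1}$. Kept triangles are edge-disjoint, so adding or removing one proposal changes at most four of them.

\emph{Regularity.} We claim that w.v.h.p., for all $j\le j_*$, all edges $xy$ of $G$ and all points $x$,
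\begin{align}\label{eq:regular}
\sum_{v:\ xv,yv\in G_j}w(xyv)=(1\pm\delta_j)\rho_j^2,\qquad\frac{\deg_{G_j}(x)}n\le(1+\delta_j)\rho_j,
\end{align}
where $\delta_j=C^jn^{-1/3}=o(1)$. This holds for $j=0$. Assume it for $j$. Then each edge of $G_j$ lies in $1\pm\delta_j$ proposals in expectation, and two edges lie in at most one common triangle. Summing over the covering triangles, a given edge is covered with probability $e^{-3}+O(\delta_j)$, and two given edges are both covered with probability $e^{-6}+O(\delta_j)$. So the conditional expectations satisfy~\eqref{eq:regular} for $j+1$ with relative error $O(\delta_j)$.

One proposal affects either quantity by $O(1/n)$. First expose the proposals containing $x$ or $y$. Their number is $O(n)$, in expectation and w.v.h.p. After that, only proposals sharing an edge with one of these matter, and their expected number is $O(n)$. Applying (K3) to each exposure, the deviation is w.v.h.p.\ at most $n^{-2/5}$. This proves~\eqref{eq:regular}, and hence (i).

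\emph{Stability.} Compare the runs on $G$ and $G'$ with the same randomness. Given~\eqref{eq:regular} in both, the proposals in round $j$ differ in at most $\rho_j^{-2}\|w-w'\|_1+2|G_j\triangle G_j'|$ triangles in expectation. Therefore
\[
\E|G_{j+1}\triangle G'_{j+1}|\le C\,\E|G_j\triangle G'_j|+\tO(|G\triangle G'|)+n^{-\omega(1)},
\]
and the same bound holds for the kept triangles. Since $C^{j_*}=\tO(1)$, this gives (ii). In (iii), the triple is present with probability $p_2$, and its deletion then changes at most four kept triangles in its round. The layers after the deletion have a law of density at most $2$ with respect to the original law, so~\eqref{eq:regular} still holds w.v.h.p. The same recursion gives (iii).
\end{proof}

\begin{algorithm}\label{alg}
The input is $H$.
\begin{enumerate}
\item[\textup{\textbf{Step 1}}] Select the gadgets $\Gamma_R$. Let $G$ be the complement of $F\cup\bigcup_R\Gamma_R$. If $G$ is not admissible, output $\emptyset$.
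\item[\textup{\textbf{Step 2}}] Compute $\mathcal N(G)$, and let $X$ be the uncovered part of $G$.
\item[\textup{\textbf{Step 3}}] A \emph{candidate} for $xy\in X$ is a triple $xyv\in H^3$ with $xv,yv\in Z$. Each edge of $X$ takes its first candidate, if any, which shares no edge of $Z$ with any other candidate for any edge. Let $Z'$ be the unused part of $Z$.
\item[\textup{\textbf{Step 4}}] Output the triples of Steps 2 and 3. For each selected gadget, also output the decomposition of $\Gamma_R\cup R$ if $R\in\cD(Z')$, and that of $\Gamma_R$ otherwise.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(b)}]
\emph{Correctness.} By Proposition~\ref{prop:gadgets} and Lemma~\ref{lem:nibble}, w.h.p.\ all gadgets exist, $G$ is admissible, and $X$ has maximum degree at most $1/(4p_3)$. Condition on such an $X$ and fix $xy\in X$. For a common $Z$-neighbour $v$ of $x$ and $y$, consider the event that $xyv\in H^3$, while $H^3$ contains no triple formed by $v$ and another edge of $X$ at $x$ or $y$. It has probability at least $p_3/2$. Since $X$ and $Z$ are edge-disjoint, these events depend on disjoint sets of triples for different $v$. So $xy$ remains uncovered with probability at most $\exp(-np_3/(4q^2))=n^{-\omega(1)}$.

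Suppose that all of $X$ is covered. The complement of $Z'$ in $K_n$ is the edge-disjoint union of the triangles of Steps 2 and 3, the gadgets, and $F\setminus Z$. All of these are decomposable, the last by $\cD(\emptyset)$. Since $K_n$ is divisible, so is $Z'$. Thus $\cD(Z')$ decomposes $Z'\cup(F\setminus Z)$, and the output is an STS contained in $H$.

\emph{Stability.} We use Lemma~\ref{lem:stable}(b). Deleting $T$ from $H$ amounts to deleting it from the $\tO(1)$ layers one at a time. Each intermediate law has density at most $2$ with respect to the law of the layers. So it suffices to show, for each layer, that the expected change of the output when $T$ is deleted from that layer sums over $T$ to $\tO(n^2)$. The event that $G$ is not admissible contributes $n^{-\omega(1)}$.

We first bound the direct effect on the step which uses the layer. Deleting $T$ from $H^0$ changes $S(T')$ only if $T$ is a triple of $S(T')$. So a deletion from $H^0$ or $H^{1,j}$ affects an alive placement only if $T$ is one of the $O(\log n)$ triples of the placement and its chains. The expected number of alive placements is $r|\cR|/2=\tO(n^2)$. The gadgets within each $\cI_j$ are edge-disjoint and have $O(\log n)$ edges. Hence inserting or removing one complete alive placement changes $O(\log n)$ members of its own $\cI_j$, and $O(r\log^2n)$ selected gadgets. The direct effect on Step 1 thus sums to $\tO(n^2)$. For Step 2 the same follows from Lemma~\ref{lem:nibble}(iii). In Step 3, inserting or removing one candidate changes $O(1)$ choices, and $\E|H^3|=\tO(n^2)$.

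Each later step uses fresh randomness, and multiplies the expected change by $\tO(1)$. A changed gadget changes $O(\log n)$ edges of $G$. A changed edge of $G$ changes $\mathcal N(G)$ and $X$ by $\tO(1)$ in expectation, by Lemma~\ref{lem:nibble}(ii). A changed edge of $X$ changes at most $np_3=\tO(1)$ candidates in expectation. A changed edge of $Z'$ changes $O(\log^3n)$ triples in Step 4, by Lemma~\ref{lem:template}(iii). So the algorithm is $\tO(1)$-stable.

\emph{Running time.} The chains present in $H^0$ are listed by adding one unit at a time. The expected number of partial chains is at most $n^3\sum_{j\le\ell}\mu^j=n^{O(1)}$. Marks are generated only for the chains found, and all other operations take polynomial time. Stop with empty output if the running time exceeds $n^{10}$ times a polynomial bound on its mean. This has probability at most $n^{-10}$, and adds $o(1)$ to the sums above.
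\end{proof}

\section{Some open questions}\label{sec:open}

The main question is whether some unstable polynomial time algorithm finds an STS below $p_*$. A reduction from a standard hardness assumption would be of interest, even for $p\le n^{-1/2-\epsilon}$.

Algorithm~\ref{alg} is stable, but we have not shown that it is approximated by a polynomial of low degree. So for polynomials we have proved only the lower bound. The same is true for Latin squares. There the divisibility conditions are equations over the integers, and the parity argument in Lemma~\ref{lem:template} would have to be replaced.

Theorem~\ref{thm:main}(a) suggests that the running time needed below $p_*$ is at least roughly $\exp(p^{-2})$. We do not know in which range of $p$ this can be attained. Finally, one can ask for the algorithmic threshold of Steiner systems with larger blocks. The difference of two such systems is no longer a surface, and we know of no analogue of~\eqref{eq:tutte}.

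\begin{thebibliography}{BKLMO17}
\small
\bibitem[BKLO16]{BKLO} B.~Barber, D.~K\"uhn, A.~Lo and D.~Osthus, \emph{Edge-decompositions of graphs with high minimum degree}, Adv. Math. 288 (2016).
\bibitem[BKLMO17]{BKLMO} B.~Barber, D.~K\"uhn, A.~Lo, R.~Montgomery and D.~Osthus, \emph{Fractional clique decompositions of dense graphs and hypergraphs}, J. Combin. Theory Ser. B 127 (2017).
\bibitem[BDG04]{BDG} J.~Bouttier, P.~Di Francesco and E.~Guitter, \emph{Planar maps as labeled mobiles}, Electron. J. Combin. 11 (2004).
\bibitem[CL08]{CL} N.~Cavenagh and P.~Lison\v ek, \emph{Planar Eulerian triangulations are equivalent to spherical Latin bitrades}, J. Combin. Theory Ser. A 115 (2008).
\bibitem[Cha09]{Cha} G.~Chapuy, \emph{Asymptotic enumeration of constellations and related families of maps on orientable surfaces}, Combin. Probab. Comput. 18 (2009).
\bibitem[DP24]{DP} M.~Delcourt and L.~Postle, \emph{Refined absorption: a new proof of the existence conjecture}, preprint (2024).
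\bibitem[DV95]{DV} H.~Djidjev and S.~Venkatesan, \emph{Planarization of graphs embedded on surfaces}, Graph-Theoretic Concepts in Computer Science (WG 1995).
\bibitem[GJ21]{GJ} D.~Gamarnik and A.~Jagannath, \emph{The overlap gap property and approximate message passing algorithms for $p$-spin models}, Ann. Probab. 49 (2021).
\bibitem[GJW24]{GJW} D.~Gamarnik, A.~Jagannath and A.~S.~Wein, \emph{Hardness of random optimization problems for Boolean circuits, low-degree polynomials, and Langevin dynamics}, SIAM J. Comput. 53 (2024).
\bibitem[GS17]{GS} D.~Gamarnik and M.~Sudan, \emph{Limits of local algorithms over sparse random graphs}, Ann. Probab. 45 (2017).
\bibitem[GHLS26]{GHLS} S.~Gong, B.~Huang, S.~Li and M.~Sellke, \emph{Stable algorithms cannot reliably find isolated perceptron solutions}, arXiv:2604.00328.
\bibitem[HS25]{HS} B.~Huang and M.~Sellke, \emph{Strong low degree hardness for stable local optima in spin glasses}, preprint (2025).
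\bibitem[JP22]{JP} V.~Jain and H.~T.~Pham, \emph{Optimal thresholds for Latin squares, Steiner triple systems, and edge colorings}, arXiv:2212.06109.
\bibitem[KKKMO23]{KKKMO} D.~Y.~Kang, T.~Kelly, D.~K\"uhn, A.~Methuku and D.~Osthus, \emph{Thresholds for Latin squares and Steiner triple systems: bounds within a logarithmic factor}, Trans. Amer. Math. Soc. 376 (2023).
\bibitem[Kee22]{Kee} P.~Keevash, \emph{The optimal edge-colouring threshold}, preprint (2022).
\bibitem[KSSS24]{KSSS} M.~Kwan, A.~Sah, M.~Sawhney and M.~Simkin, \emph{High-girth Steiner triple systems}, Ann. of Math. 200 (2024).
\bibitem[LS24]{LS} S.~Li and T.~Schramm, \emph{Some easy optimization problems have the overlap-gap property}, preprint (2024).
\bibitem[LT80]{LT} R.~J.~Lipton and R.~E.~Tarjan, \emph{Applications of a planar separator theorem}, SIAM J. Comput. 9 (1980).
\bibitem[LP22]{LP} Z.~Luria and Y.~Peled, \emph{On simple connectivity of random 2-complexes}, Discrete Comput. Geom. 67 (2022).
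\bibitem[MS25]{MS} R.~Mallarapu and M.~Sellke, \emph{Strong low degree hardness for the number partitioning problem}, arXiv:2505.20607.
\bibitem[McD98]{McD} C.~McDiarmid, \emph{Concentration}, in Probabilistic Methods for Algorithmic Discrete Mathematics, Springer, 1998.
\bibitem[R\"od85]{Rod} V.~R\"odl, \emph{On a packing and covering problem}, European J. Combin. 6 (1985).
\bibitem[SSS22]{SSS} A.~Sah, M.~Sawhney and M.~Simkin, \emph{Threshold for Steiner triple systems}, arXiv:2204.03964.
\bibitem[Tut63]{Tut} W.~T.~Tutte, \emph{A census of planar maps}, Canad. J. Math. 15 (1963).
\end{thebibliography}

\end{document}
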